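# The ground state energy of a model thin film superconductor on a large sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lowest Landau level Ginzburg–Landau model on a sphere carrying $N$ vortices. We prove that its least Abrikosov ratio is $\beta_\triangle+BN^{-1/2}+o(N^{-1/2})$ as $N\to\infty$ through all integers, where $\beta_\triangle$ is the planar triangular value and $0<B<\infty$. The constant $B$ is given by the least energy of a network of grain boundaries on the unit sphere, with a line tension derived from the planar model. No symmetry or defect structure is assumed. Magic numbers therefore affect neither the limit nor its leading correction. The proof takes as input the recently constructed sharp Gaussian minorant for the triangular lattice.

## I. INTRODUCTION

A triangular crystal cannot be wrapped on a sphere without defects. This frustration is shared by the charges in Thomson's problem, by colloids on a droplet, and by the vortices of a superconducting shell around a magnetic monopole. In each case one would like to know its cost when the number $N$ of particles is large.

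For the superconductor in the lowest Landau level (LLL), the energy is measured by the Abrikosov ratio. Dodgson [1] minimized it numerically and found especially low values at the magic numbers $N=12,32,72,132,192$. He fitted symmetric states with $N\le652$ to $1.1624+0.0648N^{-1/2}$. Supported by an elastic calculation for twelve disclinations, he concluded that the limit exceeds the planar value $1.1596$. Later physical arguments pointed the other way. Dislocations can screen the disclinations [2,3], and they collect into grain boundary scars [4,5]. Recent numerical work also suggests the planar limit [6].

The rigorous work known to us concerns flat geometries. Using the Gaussian minorant of [7], Di Fratta and Slastikov [8] and Cheng [9] proved that the triangular value is optimal on tori. Cheng also treated equality, stability on a fixed torus, and the order of the boundary correction on a disc. Crystallization of trapped condensates has been proved at energies too low to allow bulk defects [10]. Grain boundary energies have been derived for a planar model in which elasticity and dislocations are postulated [11,12].

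Here we find the leading correction on the sphere. The main result is the existence of the coefficient $B$, together with a variational formula for it. This is stronger than matching bounds of order $N^{-1/2}$, since it shows that the arithmetic of $N$ plays no part at that order.

Several ideas are borrowed. The Fourier bound comes from [8,9], and completing the energy to squares appears in [10]. Cheng [9] used Eisenstein integers to classify equality on tori. The small-angle wall follows Read and Shockley [13], the passage to a line tension follows the strategy of [11,12], and the dyadic network of walls is modelled on branched transport [14].

## II. FORMULATION

We give one flux quantum unit area, so the sphere has area $N$ and radius $R=(N/4\pi)^{1/2}$. Let $\Lambda$ be the triangular lattice of unit cell area, and put
$$
\beta_N=\min_{0\ne\psi\in{\rm LLL}}\frac{N\int|\psi|^4}{(\int|\psi|^2)^2},\qquad
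\beta=\beta_\triangle=\sum_{\lambda\in\Lambda}e^{-\pi|\lambda|^2}.
$$

**Theorem.** *There is a constant $0<B<\infty$ such that*
$$\beta_N=\beta_\triangle+BN^{-1/2}+o(N^{-1/2}).$$
*It equals $\gamma/\sqrt{4\pi}$, where $\gamma$ is the grain boundary energy (5.1).*

Optimizing the amplitude gives
$$
E_N:=\min_{\psi\in{\rm LLL}}\int(|\psi|^4-2\beta|\psi|^2+\beta)=N\beta(1-\beta/\beta_N). \tag{2.1}
$$
We must therefore prove $E_N/R\to\gamma\in(0,\infty)$. We write $\lesssim$ for inequality up to a constant and $\langle x\rangle=1+|x|$.

### A. The planar model

The planar vector potential is $\mathcal A=\pi z\wedge dz$, where $a\wedge b={\rm Im}(\bar ab)$. The LLL has the orthonormal basis $\psi_m\propto z^me^{-\pi|z|^2/2}$ and projection $P$. Magnetic translations are $T_ku(z)=e^{i\pi k\wedge z}u(z-k)$.

Let $\vartheta$ be the LLL state with simple zeros on $\Lambda$ and mean density one. It satisfies $T_\lambda\vartheta=\pm\vartheta$. Its translates, rotations and phase multiples are the *crystals*, which form a compact four-dimensional manifold $X$. A crystal rotated by $\alpha$ has *orientation* $e^{6i\alpha}$.

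The minimizers in (2.1) are uniformly bounded (Appendix A). Fix a bound $M_0$ for them and for $\vartheta$. A *field* is any measurable function on the plane, or section on the sphere, bounded by $M_0$.

Put $S(k)=\sqrt3|k|^2/2$. We use the following result.

**(G)** *There are a real radial Schwartz function $f$, a set $\mathcal N$ of positive integers and constants $c,c'>0$ such that $f(\lambda)=e^{-\pi|\lambda|^2}$ and $\hat f(\lambda)=0$ on $\Lambda\setminus\{0\}$, and*
$$\min\{e^{-\pi|k|^2}-f(k),\ \hat f(k)\}\ge c\,e^{-c'S(k)}\operatorname{dist}(S(k),\mathcal N)^2 .$$

The function is constructed in [7]. This quantitative form is Proposition 4.3 of [9], where it is derived from estimates quoted from [7]. Those estimates are computer-assisted, and we have not rechecked them.

Set $H=e^{-\pi|k|^2}-f+\hat f\ge0$. Poisson summation gives $H(0)=\beta$. The function $H$ vanishes on $\Lambda\setminus\{0\}$, and all its zeros are double zeros at positive integer values of $S$.

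Bony [15] proved that a nonnegative $C^{2M}$ function on an interval is a sum of two squares of $C^M$ functions. Apply this in the variable $1/(1+S)$, extending $H$ by zero to negative values. We obtain a complex radial function $V$ with $|V|^2=H$ and $V(0)=\sqrt\beta$. Its zeros are simple, and it has any prescribed finite amount of smoothness and decay.

### B. A local energy

The operator $\int V(k)T_k\,dk$ is diagonal in the basis $\psi_m$. Its eigenvalues $V_m$ are Laguerre coefficients of $V$, so we may assume that they decay faster than a large fixed power of $m$. For a planar field define
$$
q_v(x)=\sum_mV_m|\langle\psi_m,T_{-x}v\rangle|^2,\qquad
e_v(x)=|q_v(x)-\sqrt\beta|^2+\int_{B_1(x)}|v-Pv|^2 .
$$
For $u$ in the LLL, with $A_u(k)=\langle u,T_ku\rangle$,
$$
q_u(x)=\int V(k)A_u(k)e^{2\pi ix\wedge k}\,dk. \tag{2.2}
$$
Since $A_\vartheta=\sum_\lambda\pm\delta_\lambda$, crystals have $e=0$. The density $e_v$ is uniformly bounded. The moments of $\psi_m$ grow polynomially in $m$, so
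$$
\big(\sqrt{e_v(x)}-\sqrt{e_{v'}(x)}\big)^2\lesssim\int|v-v'|^2\langle y-x\rangle^{-30}\,dy. \tag{2.3}
$$

Let $d_v(x)$ be the distance from $v$ to $X$ in $L^2(B_1(x))$. Extend the orientation from $X$ to a Lipschitz map of $L^2(B_1)$ into the unit disc, and average it so that it is rotation covariant and phase invariant. Applied to $T_{-x}v$, it defines the local orientation $n_v(x)$.

On the sphere, let $v^x$ denote $v$ in the Lambert equal-area chart centred at $x$, in radial gauge and extended by zero. In this chart the area and vector potential are exactly planar. Define $e_v,d_v,n_v$ at $x$ to be their values for $v^x$ at the origin. Then $n_v$ is a section of the sixth power of the tangent bundle. Appendix A proves
$$
E_N\le\int e_v+O(1)\ \text{ for every field},\qquad E_N=\int e_\psi+O(1)\ \text{ for a minimizer}. \tag{2.4}
$$

Let $y$ have coordinate $z$ in the chart at $x$. Up to a rigid motion, the charts at $x$ and $y$ differ by an area-preserving map with gradient ${\rm Id}+O((|z|^2+|w|^2)/R^2)$ at $w$, and by the corresponding change of gauge. A minimizer has bounded covariant derivative. Hence (2.3) gives, for $|z|\le R/2$ and in the radially parallel frame,
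$$
\big|\sqrt{e_{\psi^x}(z)}-\sqrt{e_\psi(y)}\big|+|n_{\psi^x}(z)-n_\psi(y)|\lesssim\langle z\rangle^2/R^2. \tag{2.5}
$$
For arbitrary fields and bounded $z$, the first difference still tends uniformly to zero. This is because $e$ involves only smooth kernels and the integral of $|v|^2$ over a disc.

## III. ELASTICITY THEORY

This section concerns planar fields. We first show that $e$ controls the distance from the crystals.

Two crystals at distance $\delta$ on a unit disc are at distance $O(\rho^2\delta)$ on a unit disc a distance $\rho$ away. In each cell of a fine grid choose a point where $d^2$ is at most its cell average, and compare the nearest crystals along chains of these points. If $s_x$ is a nearest crystal at $x$, this gives
$$
\|v-s_x\|^2_{L^2(B_\rho(x))}\lesssim\rho^7\int_{B_{\rho+3}(x)}d_v^2\qquad(\rho\ge1). \tag{3.1}
$$

**Lemma 1.** *With $\omega=\langle x\rangle^{-10}$, we have $e_v\lesssim\omega*d_v^2$ and $d_v^2\lesssim\omega*e_v$.*

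*Proof.* The first bound follows from (2.3) and (3.1). For the second, we claim that for each $\kappa>0$ there is a $j$ such that every field satisfies
$$d_v(0)^2\le j\int_{B_j}e_v+\kappa\,(\omega*d_v^2)(0).$$
Suppose that $v_j$ violates this for each $j$. Pass to a subsequence along which the nearest crystals $s_j$ converge to $s$.

If $d_{v_j}(0)$ stays away from zero, then $e_{v_j}\to0$ locally. A subsequence converges in $L^2_{\rm loc}$ to a bounded LLL state with $e=0$. By Appendix B this is a crystal, a contradiction.

Otherwise we may assume $d_{v_j}(0)\to0$. Put $w_j=(v_j-s_j)/d_{v_j}(0)$. By (3.1) these functions have a uniform polynomial growth bound in $L^2$, and $w_j-Pw_j\to0$ locally. A subsequence thus converges in $L^2_{\rm loc}$ to an LLL function $w$. The linearization of $q$ at $s$ annihilates $w$, so Appendix B shows that $w$ is tangent to $X$. But in $L^2(B_1)$ it has norm one and is normal to $X$. This proves the claim.

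Since $\omega*\omega\lesssim\omega$, translating and iterating the claim with small $\kappa$ proves the lemma. ∎

The next estimate says that changing the orientation by a small amount is disproportionately expensive.

**Lemma 2.** *For $K,r\ge1$ and $\mu=\int_{B_{4r}}e_v$,*
$$
\min_{|\alpha|=1}\int_{B_r}|n_v-\alpha|\le \frac{Cr\mu}{K}+C_K(r+\mu^2), \tag{3.2}
$$
*where $C$ is independent of $K$. In particular, the left side is $\lesssim r(\mu+1)$.*

*Proof.* *Step 1.* We show that there is an $r_0(K)$ such that
$$
\int_{B_\rho}d^2\le K^2,\quad \rho\ge r_0\quad\Longrightarrow\quad\min_\alpha\int_{B_{\rho/2}}|n-\alpha|\lesssim K\rho. \tag{3.3}
$$
Fix a small $\epsilon_0$. By (3.1), $d\le\epsilon_0$ in $B_{3\rho/4}$ outside $O(K^2)$ discs of fixed radius, which we call cores.

Away from the cores, the nearest crystal defines an isometry taking its zeros to $\Lambda$. It is unique up to the discrete group of orientation-preserving symmetries of $\Lambda$. At neighbouring grid points these isometries can be chosen to differ by $O(d)$. A partition of unity combines them into a multivalued lattice coordinate $y$. Both $\operatorname{dist}(\nabla y,SO(2))$ and the error in reading $n$ from $\nabla y$ are bounded by local $L^2$ norms of $d$.

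Consider the scales $t=100^i$. Except at a number of scales bounded in terms of $K$, no two cores have separation between $t/10$ and $10t$. The cores then form clusters. About one core of each cluster take the annulus of radii $t/2$ and $4t$. Annuli about a given core at different scales are disjoint. Hence at some scale $t\le t(K)$ these annuli contain no core and carry total $\int d^2\le\epsilon_0^2$.

We use geometric rigidity [16]: on a bounded Lipschitz domain, $\|\nabla y-Q\|_2\lesssim\|\operatorname{dist}(\nabla y,SO(2))\|_2$ for some rotation $Q$, with a dilation-invariant constant. Apply it, with Poincaré's inequality, on overlapping sectors of the middle part of each annulus. The monodromy is within $O(\epsilon_0)$ of the identity and is therefore trivial. Rigidity on the whole middle part then lets us continue $y$ across the hole at comparable cost, by interpolating to a rigid motion.

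Now $y$ is single-valued on $B_{\rho/2}$. Rigidity there proves (3.3) once $\rho$ is much larger than the total area of the holes.

*Step 2.* We may assume $r\gg r_0$, since otherwise (3.2) is trivial. Lemma 1 gives $\int_{B_{3r}}d^2\lesssim\mu+1$.

Successively select disjoint discs in $B_{3r}$ with $\int d^2\ge K^2$, each of least possible radius, until none remains. Their centres form a set $Z$ of $p\lesssim(\mu+1)/K^2$ points. Put $\rho(x)=\min\{r,\operatorname{dist}(x,Z)\}$. For $x\in B_{2r}$, the disc of radius $\rho(x)/3$ about $x$ has $\int d^2<K^2$.

Where $\rho\gg r_0$, (3.3) and a partition of unity therefore give a function $w$ with
$$
|w|\le1,\qquad|\nabla w|\lesssim K\rho^{-2},\qquad\int|w-n|\lesssim K\int\rho^{-1}\lesssim Kr(p+1).
$$

*Step 3.* Integrating this gradient bound would lose a logarithm, so we modify $w$. Let $2^{j_0}$ be a large fixed multiple of $r_0$. Choose $Z\supset Z_{j_0}\supset Z_{j_0+1}\supset\cdots$, where $Z_j$ is a maximal $2^j$-separated subset of its predecessor. Stop at $2^j\approx r/100$. The sets $U_j=\bigcup_{z\in Z_j}B_{2^{j+2}}(z)$ increase, and $\rho\ge2^{j+1}$ outside $U_j$.

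Call $(z,j)$ crowded if another point of $Z_j$ lies within $100\cdot2^j$ of $z$. One of those two points is discarded within seven steps, so there are $O(p)$ crowded pairs. For each, the set $B_{2^{j+3}}(z)\setminus U_j$ contributes $O(K)$ to $\int|\nabla w|$. The exterior of the last $U_j$ also contributes $O(K)$.

The other pairs form $O(p)$ runs of consecutive $j$ with fixed $z$. Each run sweeps out a round annulus on which $|\nabla w|\lesssim K|x-z|^{-2}$. On each such annulus meeting $B_r$, replace $w$ by its value at one point of the outer circle. The change is $O(K/|x-z|)$. It has $L^1$ norm $O(Kr)$ and creates jumps of total variation $O(K)$.

Finally put $w=0$ on $U_{j_0}$, whose perimeter is $O(r_0p)$. Outside its closure, $w$ has variation $O(K(p+1))$ in $B_r$.

Consider a superlevel set above the median, or a sublevel set below it, of a real component of $w$. If its perimeter in $B_r$ is $\Pi$, its area is $\lesssim\min(r\Pi,\Pi^2)$. This is $\lesssim r\Pi'+(r_0p)^2$, where $\Pi'$ is the perimeter outside $\overline{U_{j_0}}$. The coarea formula gives (3.2) for some complex $\alpha$. We may normalize $\alpha$ because $1-|n|\lesssim d$.

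The last assertion follows by taking $K=1$ if $\mu\le r$, and is trivial otherwise. ∎

## IV. GRAIN BOUNDARIES

Let $a,a'$ be orientations, $\nu$ a unit vector, and $Q_L$ the centred square of side $L$ with a side normal to $\nu$. Define the line tension
$$
\sigma(a,a',\nu)=\inf\ \liminf_{j\to\infty}\frac1{L_j}\int_{Q_{L_j}}e_{v_j}. \tag{4.1}
$$
The infimum is over $L_j\to\infty$ and planar fields for which $n_{v_j}(L_j\,\cdot)$ converges in $L^1(Q_1)$ to $a$ on $x\cdot\nu>0$ and to $a'$ on $x\cdot\nu<0$. The tension is invariant under simultaneous rotation of its arguments, and $\sigma(a,a',\nu)=\sigma(a',a,-\nu)$. Put $g(t)=t\log(10/t)$.

### A. A wall of dislocations

**Lemma 3.** *Let $I$ be a segment of length $\ell\ge2$ and $s$ a crystal. Let $s'=e^{i\chi}s\circ\Phi$, where $\Phi$ preserves area, $|\nabla\Phi-{\rm Id}|\le\eta\le2$ within distance $\ell$ of $I$, and $d\chi=\mathcal A-\Phi^*\mathcal A$. Then $s$ on one side can be joined to $s'$ on the other, inside a thin rhombus with diagonal $I$. The points whose unit discs meet the wall contribute*
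$$\int d^2\lesssim\ell g(\eta)+\log^2\ell .$$

Any two crystals are related in this way, with $\Phi$ rigid and $\eta$ bounded by their difference in orientation.

*Proof.* A plain cut costs $O(\ell)$, so assume that $\eta$ is small. Take $s=\vartheta$ and write
$$U[b,\phi](x)=e^{i\phi(x)+i\pi x\wedge b(x)}\vartheta(x-b(x)).$$
This is a translate of $\vartheta$, up to phase, if $b$ is constant and $d\phi=2\pi b\wedge dx$. For bounded $b$, its local distance from such a crystal is controlled by local bounds for $|\nabla b|+|d\phi-2\pi b\wedge dx|$.

With $b=x-\Phi(x)$, direct substitution gives
$$
s'=U[b,\phi],\qquad|\nabla b|\le\eta,\qquad d\phi=2\pi b\wedge dx-\pi b\wedge db. \tag{4.2}
$$
By periodicity we may add any lattice vector to $b$, changing $\phi$ so that (4.2) persists. We may also add multiples of $2\pi$ to $\phi$.

Leave plain cuts of bounded length at the ends of $I$. Divide the rest at points $p_j$ into $O(\ell\eta+\log\ell)$ intervals. Their lengths $r_j$ are chosen at most $1/\eta$ and at most their distance from the ends, with neighbouring lengths comparable.

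We construct points $x_j$ near $p_j$, starting with $x_0=p_0$. Given $x_j$, let $\hat e$ be the unit vector towards $p_{j+1}$. Choose the representation with $|\phi(x_j)|\le\pi$ and $|b(x_j)-M\hat e|\le1$, where $M$ is a large constant. By (4.2), the level curve of $\phi$ through $x_j$ stays within angle $O(1/M)$ of $\hat e$ for a distance $2r_j$. Let $x_{j+1}$ be its point with the same projection on $I$ as $p_{j+1}$. Then $|x_{j+1}-p_{j+1}|\lesssim r_j/M$, so the errors do not accumulate.

Take a thin diamond with tips $x_j,x_{j+1}$, and let $\rho$ be the distance to the nearer tip. Since $|\phi|\le\pi$ at both tips, $|\phi|\lesssim1+\rho$ in the diamond. Choose $t$ passing from $0$ to $1$ across it, with $|\nabla t|\lesssim\rho^{-1}$ and $|\nabla^2t|\lesssim\rho^{-2}$. Use the field $U[b_t,t\phi]$, where
$$2\pi b_t\wedge dx=2\pi t\,b\wedge dx+\phi\,dt .$$
It equals $s$ on one side and $s'$ on the other. For $\rho\ge1$,
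$$|b_t|\lesssim1,\qquad|\nabla b_t|\lesssim1/\rho,\qquad|d(t\phi)-2\pi b_t\wedge dx|\lesssim\eta\lesssim1/\rho .$$
Thus the field is within $O(1/\langle\rho\rangle)$ of a crystal with the orientation of $s$. Each diamond costs $O(\log(2+r_j))$, and summing proves the lemma. ∎

### B. Joining grains

A *tile* for two crystals and a segment $I$ is a field that equals the respective crystals on the two sides of the line through $I$, outside the square with diagonal $I$. Its *cost* is the integral of $e$ over the infinite strip perpendicular to $I$ with base $I$. Lemmas 1 and 3 give tiles of length $L$ and cost $O(Lg(\eta)+\log^2L)$ for misorientation at most $\eta$.

**Lemma 4.** *Consider polygonal networks, on the plane or on growing spheres, that converge to a fixed finite network after division by $\ell\to\infty$. Give each face a field whose energy in that face is $O(\ell)$. Along edge $i$, suppose that outside a set of length $o(\ell)$ the two adjacent fields are within $o(1)$ of crystals on every fixed disc. Suppose these crystals admit tiles of fixed length $L_i$ and cost at most $\tau_iL_i$. Then the fields can be joined with total energy at most*
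$$\sum_{\rm faces}\int e+\sum_i(\tau_i+C/L_i)\,|{\rm edge}_i|+o(\ell).$$
*Without the hypothesis on an edge, a plain cut costs $C$ per unit length.*

*Proof.* Insert tiles consecutively along each edge, using the local chart on the sphere. Leave plain cuts at exceptional places and near vertices.

At distance $y\ge\rho\gg L_i$ from the network, (2.3) changes $\sqrt e$ by $O(y^{-14})$. The resulting change of energy is an arbitrarily small multiple of $\ell$ for large $\rho$.

Within distance $\rho$, the exceptional places contribute $o(\ell)$, since $e$ is bounded. Over any other tile, $\sqrt e$ exceeds that of the tile itself by at most $o(1)+C\langle y'\rangle^{-14}$, where $y'$ is the distance to its nearer tip. The last term adds $O(1)$ per tile. Let $\ell\to\infty$ and then $\rho\to\infty$. The same estimates prove the assertion about plain cuts. ∎

Let $\varsigma(t)$ be the least value of $\sigma$ when the angle between $a$ and $a'$ is $t\in[0,\pi]$.

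**Lemma 5.** *(a) Given $a,a',\nu$, $\eta\ge0$ and $\epsilon>0$, there are arbitrarily large $L$ for which any crystals with orientations within $\eta$ of $a,a'$ admit a tile of normal $\nu$ and cost at most $(\sigma(a,a',\nu)+Cg(\eta)+\epsilon)L$.*

*(b) The function $\sigma$ has modulus of continuity $Cg$. For integers $m\ge1$ with $mt\le\pi$,*
$$
\varsigma(t)\le\sigma\le2\varsigma(t),\qquad\varsigma(mt)\le2m\varsigma(t),\qquad t\lesssim\varsigma(t)\lesssim g(t),\qquad\lim_{t\to0}\varsigma(t)/t=\infty .
$$

*Proof.* The small-angle tiles and Lemma 4 give $\sigma\lesssim g(t)$.

For (a), take an optimal sequence in (4.1), which exists by diagonalization, and fix a small $\xi$. In interior subsquares Lemma 1 gives $\int d^2=O(L_j)$. By Fubini's theorem we can choose lines parallel to the interface, one on each side at distance between $\xi L_j/2$ and $\xi L_j$, with the following property. Outside a set of length $o(L_j)$, the field is locally within $o(1)$ of crystals whose orientations tend to $a$ and $a'$ respectively.

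Keep $v_j$ in the centred rectangle of length $(1-4\xi)L_j$ between these lines, and use the prescribed crystals outside. Join along the long sides by small-angle tiles of large fixed length. Use plain cuts on the short sides and on the rest of the interface, at cost $O(\xi L_j)$. Lemma 4 proves (a). The bound is uniform because the prescribed crystals may vary with $j$.

By (a) and Lemma 4, any planar polygonal arrangement of orientations can be realized with asymptotic energy at most $\int\sigma$. We may therefore use such arrangements, converging to a straight interface, as competitors in (4.1).

A thin intermediate layer gives
$$\sigma(a,a'',\nu)\le\sigma(a,a',\nu)+\sigma(a',a'',\nu).$$
This proves continuity in the orientations, and rotation invariance gives continuity in $\nu$. Rotating $\nu$ alone by $\pi/3$ leaves $\sigma$ unchanged. A fine zigzag with two such normals shows that changing $\nu$ changes $\sigma$ by at most a factor $2/\sqrt3$. The first two inequalities in (b) follow.

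Finally, (3.2) on the disc of radius $L_j/8$ gives $t\le C\sigma/K+C_K\sigma^2$ for every $K$. Together with $\sigma\lesssim g(t)$, this proves the remaining assertions. ∎

### C. A grain on a sphere

A *cell* will be the central projection of a dyadic square on a face of a circumscribed cube. Straight segments project to geodesics. In a cell we measure orientations in the frame transported radially from its centre.

**Lemma 6.** *Fix a small $h$, a cell of diameter at most $hR$, and an orientation $\alpha$. There is a random field such that, uniformly for $x$ in the closed cell,*
$$\mathbb E\,e(x)\lesssim\frac{h\log(1/h)+o(1)}R .$$
*With probability $1-o(1)$, it is within $o(1)$, on any fixed disc about $x$, of a crystal with orientation $\alpha+O(h^2)$.*

*Proof.* Project a tangent square of side $10hR$, centred on the cell, onto the sphere. Subdivide it dyadically down to leaves of size $\ell\approx R^{0.6}$. Transport $\alpha$ from the centre of each square to the centres of its children. On each leaf, put a crystal of the resulting orientation in the Lambert chart at its centre. The strain is $O(\ell^2/R^2)$, with total cost $O(\ell^4/R^2)=o(R)$.

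In the chart of one leaf, the field of a neighbour has the form $s'$ of Lemma 3. If their last common ancestor is in generation $j$, the holonomy gives $\eta\lesssim4^{-j}h^2$. Such edges have total length $O(2^jhR)$. Join all neighbours by Lemma 3, whose thin rhombi are disjoint. By Lemma 1, the energy away from the outer boundary is
$$
\lesssim\sum_j2^jhR\,g(4^{-j}h^2)+(R/\ell)^2\log^2R+o(R)\lesssim hR\,g(h^2)+o(R).
$$
There are $O(R)$ diamond tips. Far from them, the field is locally close to a crystal of orientation $\alpha+O(h^2)$.

Now rotate the pattern so that its centre moves along a geodesic to a uniformly chosen point within distance $hR$. Each $x$ then samples the pattern with probability density $O((hR)^{-2})$. Both assertions follow. ∎

Joining finitely many such cells by plain cuts, and using (2.4), gives
$$E_N\lesssim R. \tag{4.3}$$

## V. THE LARGE $N$ LIMIT

Let $\Theta$ be a unit section of bounded variation (BV) of the sixth power of the tangent bundle. Its covariant derivative has a jump part on a set $J_\Theta$ and a diffuse part $D^d\Theta$. We use the standard theory of these objects [17]. Define
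$$
F_K(\Theta)=\int_{J_\Theta}\min\{\sigma(\Theta^+,\Theta^-,\nu),K|\Theta^+-\Theta^-|\}\,d\mathcal H^1+K|D^d\Theta|,\qquad
\gamma=\lim_{K\to\infty}\inf_\Theta F_K(\Theta), \tag{5.1}
$$
where the infimum is on the unit sphere. The limit exists by monotonicity. It charges each boundary its line tension and forbids gradual turning within the grains. The functional $F_K$ scales as a length.

Lemma 5 gives $F_K\gtrsim|D\Theta|$ for $K\ge1$. The sphere has no parallel unit section of this bundle, so BV compactness gives $\gamma>0$.

### A. Lower bound

**Lemma 7.** *Let $v_j$ be planar fields, $L_j\to\infty$ and $\int_{B_{4L_j}}e_{v_j}=O(L_j)$. A subsequence of $n_{v_j}(L_j\,\cdot)$ converges in $L^1(B_1)$ to a unit BV function $\Theta$ with*
$$D^d\Theta=0,\qquad\int_{J_\Theta\cap B_1}\sigma\le\liminf L_j^{-1}\int_{B_{L_j}}e_{v_j}.$$

*Proof.* Rescale the energy measures, divide by $L_j$, and pass to a weak limit $\mu$. The last assertion of Lemma 2 bounds both the variation of mollifications of $n$ and their $L^1$ distance from $n$. This gives compactness and a BV limit. It has modulus one by Lemma 1.

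For a mollifier $\varphi_\rho$, the limit of (3.2) gives
$$
|\nabla(\Theta*\varphi_\rho)(x)|\lesssim\frac m{\rho^2}\Big(\frac1K+C_K\frac m\rho\Big),\qquad m=\mu(B_{5\rho}(x)). \tag{5.2}
$$
Outside a set of $\sigma$-finite length, $\mu(B_\rho(x))/\rho\to0$. That exceptional set carries no diffuse derivative. Take a compact set on which this convergence is uniform, and integrate (5.2) over its $\rho$-neighbourhood. As $\rho\to0$, we find that $|D\Theta|$ gives the compact set mass $O(1/K)$. Since $K$ is arbitrary, Egorov's theorem yields $D^d\Theta=0$.

At almost every jump point, blow up on squares aligned with the normal. A diagonal sequence is admissible in (4.1). Hence the density of $\mu$ with respect to length on $J_\Theta$ is at least $\sigma$. ∎

We need a version that is uniform in the energy. Given $K,\epsilon$, every planar field and sufficiently large $L$ admit a unit BV function $\Theta$ on $B_L$ with
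$$
F_K(\Theta;B_L)+\frac1{\epsilon L}\int_{B_L}|\Theta-n_v|\le\int_{B_L}e_v+\epsilon\int_{B_{4L}}e_v+C_{K,\epsilon}. \tag{5.3}
$$
To see this, put $m=L^{-1}\int_{B_{4L}}e_v$. For sufficiently small $m$, take the constant supplied by (3.2) with a large parameter. For $m\ge2\pi/\epsilon^2$, any constant works. In the remaining compact range of $m$, a sequence of counterexamples would contradict Lemma 7, because the term $\epsilon mL$ absorbs errors $o(L)$.

Now let $\psi$ minimize (2.1). We first construct a rough orientation field. Tile the sphere by cells of size $L'\approx R^{0.6}$. On each, use the constant given by Lemma 2 on a disc containing that cell and its neighbours. By (2.5) and (4.3), the resulting field $\Theta_0$ satisfies
$$
|D\Theta_0|\lesssim R,\qquad\int|\Theta_0-n_\psi|\lesssim L'R. \tag{5.4}
$$
Here the additive errors are $O(1)$ per cell, and there are $O(R^{0.8})$ cells.

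Fix $K$ and a small $\tau$, and put $L=R^{0.7}$. Pack all but a fraction $\tau$ of the sphere by disjoint caps with chart radii $L_i\in[c_\tau L,L]$. Their fourfold enlargements have overlap at most $C_\tau$. Averaging over rotations of the packing, we can arrange that $\Theta_0$ has variation $O(\tau R)$ outside the concentric caps of radii $(1-\tau)L_i$.

In each cap choose $\Theta_i$ by (5.3). Use it inside a circle of radius between $(1-\tau)L_i$ and $L_i$, and keep $\Theta_0$ elsewhere. For a suitable radius, the new jump costs at most
$$\frac{2K}{\tau L_i}\int_{{\rm cap}_i}\big(|\Theta_i-n_\psi|+|n_\psi-\Theta_0|\big).$$
For $\epsilon<\tau/4K$, the first term is absorbed by (5.3). By (5.4), the second sums to $o(R)$.

The passage between charts and sphere also costs $o(R)$. The squared errors in (2.5) sum to $O(L^4/R^2)=O(R^{0.8})$. The errors in orientation and connection contribute $O(L)$, with constants depending on $K,\tau,\epsilon$. Distortion of lengths and normals changes $F_K$ by a relative $o(1)$, because its jump density is continuous and equals $K|\Theta^+-\Theta^-|$ for small jumps.

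Summing (5.3) therefore gives
$$R\inf F_K\le E_N+C(K\tau+C_\tau\epsilon)R+o(R).$$
Let $R\to\infty$, $\epsilon\to0$, $\tau\to0$ and $K\to\infty$, in that order. We obtain
$$\gamma\le\liminf E_N/R<\infty. \tag{5.5}$$

### B. Upper bound

We approximate a nearly optimal $\Theta$ by finitely many polygonal grains. This requires rounding its angle to a carefully chosen step $\delta$.

Every small interval $(y,2y]$ contains a number $\delta$ with
$$
\varsigma(\delta)/\delta\le2\varsigma(t)/t\qquad(0<t\le\delta). \tag{5.6}
$$
Indeed, minimize $\varsigma(t)/t$ on $(0,2y]$, take the largest multiple of the minimizer in that interval, and use Lemma 5(b).

Fix $\epsilon>0$. Choose $\epsilon\ge\delta_1>\dots>\delta_J$, with $J\approx1/\epsilon$, decreasing so quickly that
$$
\int_{\delta_{j+1}}^{\delta_j/2}\frac{dt}{g(t)}\ge\frac1\epsilon,\qquad
\frac{\varsigma(t)}t\ge\frac{g(\delta_j)}{\epsilon\,\delta_j}\quad(t\le\delta_{j+1}). \tag{5.7}
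$$
This is possible because $\int_0dt/g(t)$ diverges and $\varsigma(t)/t\to\infty$. Take $K\ge g(\delta_J)/(\epsilon\delta_J)$ so large that the minimum in (5.1) equals $\sigma$ for jump angles $t\ge\delta_J$. Choose $\Theta$ with $F_K(\Theta)\le\gamma+\epsilon$.

For some $j$, the jumps with $\delta_{j+2}\le t<\delta_j$ contribute $O(\epsilon)$ to $F_K$. Also,
$$\int_0^\pi\mathcal H^1\{t\ge y\}\,dy\lesssim|D\Theta|\lesssim1 .$$
By (5.7), some $y\in[\delta_{j+1},\delta_j/2]$ has $g(y)\mathcal H^1\{t\ge y\}\lesssim\epsilon$. Choose $\delta\in(y,2y]$ satisfying (5.6). Then
$$
g(\delta)\,\mathcal H^1\{t\ge\delta\}\lesssim\epsilon,\qquad
\frac{\varsigma(\delta)}\delta\Big(\int_{\{t<\delta\}}t\,d\mathcal H^1+|D^d\Theta|\Big)\lesssim\epsilon. \tag{5.8}
$$
For the second bound, use (5.6) when $t\ge\delta_{j+2}$. For smaller jumps and the diffuse part, use (5.7) and the choice of $K$.

Tile the unit sphere by cells of diameter comparable to $h=\delta^{2/3}$, whose edges carry none of $|D\Theta|$. In each cell write $\Theta=e^{i\theta}$, using a branch of the argument with a uniformly random cut. By the coarea formula, the artificial jumps have total expected length $O(1)$. The cell frames add $O(h)$ to the total diffuse variation.

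Replace $\theta$ by $\delta\lfloor\theta/\delta+\xi\rfloor$, with $\xi$ uniform in $[0,1]$. By coarea, its expected variation on any Borel set equals that of $\theta$. The expected line energy of the resulting finite partition has four contributions:

- The original jumps with $t\ge\delta$ cost at most $F_K(\Theta)+O(\epsilon)$, by continuity of $\sigma$ and (5.8).
- The remaining artificial jumps cost $O(g(\delta))$.
- All other jumps inside cells cost at most $C\varsigma(\delta)/\delta$ times their variation. By (5.8), their total is $O(\epsilon+h\log(1/\delta))$.
- The cell edges cost $O(g(\delta)/h)$.

The expected total length is $O(1/\delta)$, and $g(h^2)/\delta\to0$. For any fixed constant $C$, some realization therefore satisfies
$$
\int_{\rm walls}\big(\sigma+Cg(h^2)\big)\le\gamma+o_\epsilon(1), \tag{5.9}
$$
where $o_\epsilon(1)\to0$ as $\epsilon\to0$.

A BV function with finitely many values on a bounded Lipschitz domain can be approximated in $L^1$ by polygonal ones, with convergence of continuous interfacial energies [18, Theorem 2.1 and Corollary 2.4]. Apply this in each cell. The total variations converge, so the boundary traces do too. We may thus assume in (5.9) that the walls are finitely many geodesic segments.

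Enlarge this fixed partition to radius $R$, and fill each grain with the random field of Lemma 6. The expected energy of all the grains is $O(h\log(1/h)R)+o(R)$. By Markov's inequality, we can choose realizations with this order of energy that satisfy the edge hypothesis of Lemma 4. Along each wall the orientations vary by $O(h^2)$. We may therefore insert the tiles of Lemma 5(a), with $\eta=O(h^2)$ and arbitrarily large fixed lengths.

Lemma 4, (5.9) and (2.4) now give $\limsup E_N/R\le\gamma+o_\epsilon(1)$. With (5.5), this proves $E_N/R\to\gamma$, and hence the theorem. ∎

## VI. CONCLUSIONS

The ground state on the sphere has the planar energy per vortex in the thermodynamic limit, contrary to the extrapolation in [1]. Curvature costs a total energy asymptotic to a fixed positive multiple of the radius. That multiple is determined by a grain boundary problem in which $N$ no longer appears.

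In particular, $\beta_N-\beta_{N'}=o(N^{-1/2})$ whenever $N'/N\to1$. Any advantage of a magic number over its neighbours is eventually negligible compared with the frustration they share.

We have not evaluated $B$ or obtained a rate for the remainder. The coefficient $0.0648$ in [1] belongs to a fit with a different limiting value and should not be identified with $B$. A numerical value would require the planar tension (4.1) and a solution of (5.1).

## APPENDIX A: LOCAL ENERGY ON A SPHERE

**Boundedness.** The spherical projection $P_N$ has kernel bounded by $2e^{-\pi\operatorname{dist}^2/2}$. A minimizer satisfies $P_N(|\psi|^2\psi)=\beta\psi$. Test this equation against $w\psi$, with $w=e^{-\epsilon\operatorname{dist}(x,\cdot)}$. Since $(1-P_N)(w\psi)=[w,P_N]\psi$, the kernel bound and Hölder's inequality give
$$\int w|\psi|^4\le\beta\int w|\psi|^2+C\epsilon\int w|\psi|^4 .$$
For small fixed $\epsilon$, this bounds $\int w|\psi|^4$ uniformly in $x$ and $N$. The reproducing formula then bounds $\psi$ and its covariant derivative.

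**The planar identity.** Insert $|u\rangle\langle u|=\int A_u(-l)T_l\,dl$ in the product $A_u(k)A_u(k')$, and use $T_aT_b=e^{i\pi a\wedge b}T_{a+b}$. The function $G(\eta,y)=A_u(\eta/2+y)A_u(\eta/2-y)$ then satisfies
$$
G(\eta,y)=\int e^{2\pi iy\wedge y'}G(\eta,y')\,dy'. \tag{A1}
$$
At $\eta=0$ this is the known self-duality of $|A_u|^2$. The symplectic Fourier transform of $|u|^2$ is $e^{-\pi|k|^2/2}A_u$. For square-integrable $u$, (2.2) therefore gives
$$
\int|q_u|^2=\int H|A_u|^2=\int e^{-\pi|k|^2}|A_u|^2=\int|u|^4. \tag{A2}
$$
Taking the trace of $\int VT_k\,dk$ also gives $\sum_mV_m=\sqrt\beta$.

Let $\Pi_j$ project two particles onto relative angular momentum $j$, and put $w_j(m,m')=\|\Pi_j(\psi_m\otimes\psi_{m'})\|^2$. The vectors $u\otimes u$ span the symmetric tensors. Polarizing (A2) thus yields
$$
\sum_{m,m'}V_m\bar V_{m'}w_j(m,m')=\delta_{j0}\qquad(j\text{ even}). \tag{A3}
$$

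**Transfer to the sphere.** In a Lambert chart the spherical basis is
$$
\psi_m^N=\Big[(1+N^{-1})\binom Nm\Big]^{1/2}(\pi/N)^{m/2}z^m(1-\pi|z|^2/N)^{(N-m)/2}.
$$
Taylor expansion and Gaussian tails give $\|\psi_m^N-\psi_m\|_1\lesssim\langle m\rangle^C/N$. Let $c_m(x)$ be the coefficients of a bounded field in this basis centred at $x$. Then
$$q_v=q^N+O(1/N),\qquad q^N=\sum_{m\le N}V_m|c_m|^2 .$$
The same expansion makes the second term of $e_\psi$ of order $N^{-2}$ for a bounded spherical LLL state.

For such a state, let $\Pi_j^N$ project onto total spin $N-j$, and define $w_j^N$ as above. Schur orthogonality gives
$$
\int|c_m|^2=\frac N{N+1}\int|\psi|^2,\qquad
\int|c_mc_{m'}|^2=\sum_{j\ {\rm even}}b_jw_j^N(m,m'),
$$
where $b_j=N\|\Pi_j^N(\psi\otimes\psi)\|^2/(2N-2j+1)$. Summing over $m+m'=j$ shows that $b_j\lesssim N\langle j\rangle^C$.

On the space $m+m'=M$, the operator $J_-J_+/2N$ differs by $O(M^2/N)$ from the planar centre-of-mass number operator. The latter has simple eigenvalues with unit gaps. Hence $w_j^N-w_j=O(M^2/N)$, and both vanish for $j>M$.

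Now (A3), the decay of $V_m$, and $|\psi|^2=(1+N^{-1})|c_0|^2$ give
$$
\int|q^N-\sqrt\beta|^2=\int(|\psi|^4-2\beta|\psi|^2+\beta)+O(1).
$$
Apply this to a minimizer, and to $P_Nv$ for a general field, to obtain (2.4).

## APPENDIX B: STATES OF ZERO ENERGY

For LLL functions of polynomial growth, $A_u$ is a tempered distribution, and (A1) persists by continuity. We choose the smoothness and decay of $V$ to exceed the finite orders that occur in Lemma 1.

Suppose that $e^{2\pi iS}A_u=A_u$. Then multiplication by $e^{2\pi i(S(k)-S(k'))}=e^{2\pi i\sqrt3\,\eta\cdot y}$ fixes $G$. By (A1), $A_u\otimes A_u$ is invariant under the shear
$$
(k,k')\mapsto(k+i\sqrt3\,\eta,\ k'-i\sqrt3\,\eta),\qquad\eta=k+k'. \tag{B1}
$$
Write $\mathcal O=\mathbb Z[e^{i\pi/3}]$. We shall use the fact that $12z\in\mathcal O$ and $|z|^2\in\mathbb Z$ imply $z\in\mathcal O$. It holds because only one prime of $\mathcal O$ lies above each of $2$ and $3$.

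**Bounded solutions.** If $e_u=0$, then (2.2) gives $VA_u=\sqrt\beta\,\delta_0$. The zeros of $V$ are simple and lie at integer $S$, so (B1) applies.

For $k,k'$ in the support of $A_u$, both numbers $S(k\pm i\sqrt3\eta)$ are integers. Their sum and difference show that $6S(k+k')$ and $6\,k\wedge k'$ are integers. Thus $z=(\sqrt3/2)\bar kk'$ satisfies $12z\in\mathcal O$. Since $|z|^2=S(k)S(k')$, we have $z\in\mathcal O$.

Consequently $S$ is integer-valued on the $\mathcal O$-module generated by the support. That module is discrete, so it is either zero or a triangular lattice of integer cell area $m$.

The identity $\Delta\log|u|^2=4\pi(\sum_{\rm zeros}\delta-1)$ excludes constant density, and hence the first case. In the second, the bounded function $|u|^2$ is periodic with cell area $1/m$. The same identity gives $1/m$ zeros per cell, so $m=1$. Thus $u$ is a multiple of a crystal. Its mean density is one because $A_u=\delta_0$ near the origin.

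**Linearized solutions.** Let $w$ be an LLL function of polynomial growth annihilated by the linearization of $q$ at $\vartheta$. Put
$$C(k)=\langle\vartheta,T_kw\rangle,\qquad C^*(k)=\overline{C(-k)},\qquad A_1=C+C^*.$$
Then $VA_1=0$. Linearizing (A1) shows that $A_1\otimes A_\vartheta+A_\vartheta\otimes A_1$ is invariant under (B1).

Suppose that $k\notin\Lambda$ lies in the support of $A_1$. Applying the shear to $(k,0)$ gives $(1+i\sqrt3)k\in\Lambda$ or $i\sqrt3k\in\Lambda$. Since $S(k)$ is an integer, the arithmetic fact above forces $k\in\Lambda$. Hence $A_1$ is supported on $\Lambda$.

Periodicity of $\vartheta$ gives
$$A_1(k+\lambda)=\pm\big(e^{-i\pi\lambda\wedge k}C(k)+e^{i\pi\lambda\wedge k}C^*(k)\big).$$
Off $\Lambda$, these equations for all $\lambda$ force $C=0$. Near the origin $V\ne0$, so $C^*=-C$ there. The simple zero of $V$ on the first shell then gives, near the origin,
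$$(2\lambda\cdot k+|k|^2)(\lambda\wedge k)\,C=0$$
for each shortest $\lambda$. Combining $\lambda$ with $-\lambda$ yields ${\rm Im}\big((\bar\lambda k)^2\big)C=0$. Using the different lattice directions, we get $k^2C=\bar k^2C=0$.

Near the origin, $C$ is therefore a combination of $\delta$, $\partial\delta$, $\bar\partial\delta$ and $\partial\bar\partial\delta$. The condition $C^*=-C$ leaves four real parameters. These determine $C$ everywhere by periodicity, and hence determine $w$. The tangent space to $X$ already supplies four independent solutions, so there are no others.

## References

1. M. J. W. Dodgson, *Investigation on the ground states of a model thin film superconductor on a sphere*, arXiv preprint (December 1995).
2. M. J. W. Dodgson and M. A. Moore, Phys. Rev. B **55**, 3816 (1997).
3. A. Pérez-Garrido, M. J. W. Dodgson and M. A. Moore, Phys. Rev. B **56**, 3640 (1997).
4. M. J. Bowick, D. R. Nelson and A. Travesset, *Interacting topological defects on frozen topographies*, arXiv:cond-mat/9911379.
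5. A. R. Bausch et al., *Grain boundary scars and spherical crystallography*, arXiv:cond-mat/0303289.
6. K. Sony, Y. He and C.-C. Chien, arXiv:2604.05216.
7. OpenAI, *An atomic certificate for triangular-lattice universal optimality*, preprint (26 September 2026), github.com/openai/math.
8. G. Di Fratta and V. V. Slastikov, arXiv:2611.17543.
9. Q. Cheng, *The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability*, arXiv:2612.12459.
10. G. Di Fratta and V. V. Slastikov, *Vortex crystallization in rapidly rotating Bose–Einstein condensates*, Part I, arXiv:2612.25476; see also Part II, arXiv:2612.37587.
11. G. Lauteri and S. Luckhaus, arXiv:1608.06155.
12. M. Fortuna, A. Garroni and E. Spadaro, arXiv:2306.07742.
13. W. T. Read and W. Shockley, Phys. Rev. **78**, 275 (1950).
14. Q. Xia, Commun. Contemp. Math. **5**, 251 (2003).
15. J.-M. Bony, Bull. Soc. Math. France **133**, 619 (2005), Théorème 1.
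16. G. Friesecke, R. D. James and S. Müller, Comm. Pure Appl. Math. **55**, 1461 (2002), Theorem 3.1.
17. L. Ambrosio, N. Fusco and D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems* (Oxford, 2000).
18. A. Braides, S. Conti and A. Garroni, *Density of polyhedral partitions*, Calc. Var. Partial Differential Equations **56**, 28 (2017).
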